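\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\EE}{\mathbb E}
\newcommand{\dwp}{d_{\mathrm{WP}}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Pach}{Pach}

\begin{document}

\title[Equidistribution of triangulated surfaces]{Large genus equidistribution of triangulated surfaces in moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brooks, Makover and Mirzakhani asked how surfaces glued from equilateral triangles are distributed in moduli space. We show that a uniformly random genus $g$ surface with $T$ triangles can be turned into a Weil--Petersson random surface, up to Teichm\"uller distance $1$, by $O(T)$ Pachner moves. The constant does not depend on the genus. When $T=o(g\log g)$, we also show that triangulated surfaces equidistribute in moduli space, with the Weil--Petersson metric scaled to have diameter $1$. In fact, a family of such surfaces equidistributes if and only if it has $g^{(2-o(1))g}$ members. The results apply equally to random covers of a fixed triangulated surface.
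\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper compares two ways of choosing a Riemann surface of large genus $g$ at random. The first, due to Brooks and Makover \cite{BM04}, is to glue $T$ equilateral triangles. The result is called a triangulated surface. The second, studied by Mirzakhani \cite{Mir13}, is to sample from the Weil--Petersson probability measure $\mu_g$ on the moduli space $\M_g$. The two models have much in common. For example, both give expanders of logarithmic diameter, and neither has short pants decompositions \cite{GPY11}. This led to the following question in \cite{BM04} and \cite{Mir10}.

\begin{question}\label{q1}
How is the counting measure on triangulated surfaces related to $\mu_g$?
\end{question}

Vasudevan \cite{Vas24} proved that a Teichm\"uller $1$-ball contains at most $C^T$ surfaces with $T$ triangles, and that every $1$-ball with thick center contains a surface with at most $Cg$ triangles. Here and below, $C$ is a universal constant which may change from line to line. These bounds answer Question \ref{q1} up to an exponential factor. They leave open the possibility that nearly all triangulated surfaces lie in an exponentially small part of moduli space, far from a typical point. So we ask for more.

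\begin{question}\label{q2}
Can the two random surfaces be sampled together so that they are close to each other?
\end{question}

We show that they can. A \emph{Pachner move} is a flip of an edge, a subdivision of one triangle into three, or the inverse of such a subdivision.

\begin{theorem}\label{simple}
Let $g\ge2$ and let $T\ge4g-2$ be even. Let $S$ be a uniformly random genus $g$ triangulated surface with $T$ triangles, and let $X$ have law $\mu_g$. Then $S$ and $X$ can be coupled so that, with probability at least $1-C/g$, a sequence of at most $CT$ Pachner moves takes $S$ into the Teichm\"uller $1$-ball around $X$.
\end{theorem}

Thus a bounded number of local changes per triangle converts one model into the other. For comparison, if $T=O(g)$ and the two surfaces are independent, then order $g\log g$ moves are needed.

\subsection{Statement of main results}

Let $\Pach(S,X)$ be the least number of Pachner moves which turn $S$ into a triangulated surface within Teichm\"uller distance $1$ of $X$. Our main theorem says that the distance from a model to the Weil--Petersson model is governed by the entropy of the model alone.

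\begin{theorem}\label{main}
Let $S$ be a random triangulated surface of genus $g\geq 2$ with at most $T$ triangles, let $X$ have law $\mu_g$, and let $D\ge0$.
\begin{enumerate}
\item Suppose that every value of $S$ has probability at most $e^Dg^{-2g}$. Then in some coupling, $\Pach(S,X)\le C(D+T)$ with probability at least $1-C/g$.
\item Suppose that $S$ takes at most $e^{-D}g^{2g}$ values. Then in every coupling, $\Pach(S,X)\ge D/C-CT$ with probability at least $1-e^{-g}$.
\end{enumerate}
\end{theorem}

Part (2) is a standard counting bound. It shows that part (1) is sharp, up to the constant and the additive term $O(T)$, for the uniform measure on \emph{every} set of triangulated surfaces.

Next we measure closeness in the Weil--Petersson metric $\dwp$. Cavendish and Parlier \cite{CP12} and Wu \cite{Wu26} showed that $\diam\M_g$ has order $\sqrt g\log g$ in this metric. The Wasserstein distance $\mathcal W(\nu,\mu_g)$ is the infimum of $\EE\,\dwp(S,X)$ over couplings of $S\sim\nu$ and $X\sim\mu_g$. We say that measures $\nu_g$ \emph{equidistribute} if
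$$\mathcal W(\nu_g,\mu_g)=o(\diam\M_g)\qquad\text{as }g\to\infty.$$
Equivalently, once $\M_g$ is scaled to have diameter $1$, we have $\int f\,d\nu_g-\int f\,d\mu_g\to0$ uniformly over $1$-Lipschitz functions $f$.

\begin{theorem}\label{wp}
Under the hypothesis of Theorem \ref{main}(1), the law $\nu$ of $S$ in $\M_g$ satisfies
$$\mathcal W(\nu,\mu_g)\le C\left(\frac{D+T}{g\log g}\right)^{1/8}\sqrt g\log g.$$
\end{theorem}

\begin{cor}\label{iff}
For each $g$, let $\mathcal F_g$ be a nonempty set of genus $g$ triangulated surfaces with at most $T_g=o(g\log g)$ triangles. The uniform measures on $\mathcal F_g$ equidistribute if and only if $|\mathcal F_g|\ge g^{(2-o(1))g}$. In particular, the set of all genus $g$ surfaces with $T_g$ triangles equidistributes, for even $T_g\ge 4g-2$.
\end{cor}

The same argument gives a concentration theorem which does not mention triangulations.

\begin{theorem}\label{conc}
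Let $\delta\ge1/\log g$. Let $A,A'\subset\M_g$ be Borel sets of surfaces with systole at least $1$, each of $\mu_g$-measure at least $g^{-\delta g}$. Then $\dwp(A,A')\le C\delta^{1/8}\sqrt g\log g$.
\end{theorem}

\begin{remark}
The uniform measure satisfies the hypothesis of Theorem \ref{main}(1) with $D=CT$; see Section \ref{sec:proofs}. So does the Brooks--Makover model conditioned to be connected of genus $g$, since its weights differ from uniform ones by a factor of at most $3T$.
\end{remark}

\begin{remark}
Fix a triangulated surface of genus $2$. Its fundamental group has $(2+o(1))n(n!)^2$ subgroups of index $n$ \cite{MP02}, and a triangulation with $T$ triangles arises from at most $3T$ of them. So Theorems \ref{main}(1) and \ref{wp} apply to random covers, with $D+T=O(g)$.
\end{remark}

\begin{remark}
We do not obtain a coupling at bounded Teichm\"uller distance, because the moves in Theorem \ref{simple} may pile up on a small part of the surface. We also do not expect the exponent $1/8$ to be optimal.
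\end{remark}

\subsection{Key ideas in the proofs}

Both kinds of surface can be encoded by gluings of a $4g$-gon, at the price of an exponential factor. We then have to show that any two large sets of gluings are close. There are three steps.

\begin{enumerate}
\item We cut the surface into pieces and attach some spare handles to one piece. The handles are wired as a network of random switches. Each switch either increases the entropy of the piece, or shows that its law is nearly invariant under transpositions. In the second case, changing a few edges makes the piece uniformly random.

\item After this change, the spare handles can be detached again. They have their original law and are independent of all the pieces, so the same handles serve for the next piece. The handles and the replacement edges are borrowed from a subsurface of genus about $\eta g$. This reduces the problem to that subsurface.

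\item For Theorem \ref{wp}, we let $\eta\to0$ and use the diameter of the smaller moduli space. For Theorem \ref{main}, we fix $\eta$ and use induction. The induction gives a linear bound because the number of switches used is proportional to the entropy gained.
\end{enumerate}

Section 2 sets up the combinatorics and Section 3 relates it to the Weil--Petersson metric. Steps (1) and (2) are in Section 4, and step (3) is in Section 5. Section 6 deduces the main results.

\subsection{Comments and references}

Counting arguments that treat the two models in parallel appear in \cite{GPY11}. Janson and Louf \cite{JL23} found that random one-face maps and Weil--Petersson surfaces can have the same statistics of short curves. Repeated cutting was used to bound diameters in \cite{CP12} and \cite{DP19}. Deriving concentration from couplings and entropy is a method of Marton \cite{Mar86}, and concentration for permutations goes back to Maurey \cite{Mau79}. Those inequalities concern changing a small fraction of the edges, and give nothing for sets of measure $e^{-Cg}$ with $C$ large. The reusable handles are what take us past this threshold. In Section 3, the estimate for stretching cylinders follows Wolpert \cite{Wolp75}, and the use of the collapsing map follows Tanigawa \cite{Tan97}.

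\section{Preliminaries}

\subsection{Triangulations}

Surfaces are oriented. Triangulations may have loops, multiple edges and self-folded triangles, and are considered up to isomorphism. A closed triangulated surface of genus $g$ has at least $4g-2$ triangles. Two triangulations of a compact surface which agree on the boundary are related by Pachner moves: equalize the numbers of vertices, then use flips \cite{Hat91}. For polygons we need a linear bound, which is well known in various forms.

\begin{lemma}\label{disk}
Two triangulations of a polygon with at least two sides, each having at most $N$ triangles, are related by $O(N)$ Pachner moves.
\end{lemma}

\begin{proof}
Fix a boundary vertex $v$. As long as some triangle at $v$ has an interior side not incident to $v$, flip that side. Each flip creates an edge incident to $v$. After $O(N)$ flips, every interior edge is incident to $v$.

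Now let $x$ be an interior vertex. Flip edges at $x$ until $x$ has degree $1$; the new edges are loops at $v$. Then $x$ lies in a digon made of two triangles. Unless this digon is the whole polygon, it forms a triangle together with one neighbor, and $O(1)$ moves remove $x$. The total number of moves is $O(N)$. We end at the fan based at $v$, or at a fixed triangulation of the digon.
\end{proof}

\subsection{Ribbon graphs and diagrams}

A \emph{ribbon graph} is a connected graph embedded in a closed surface so that all faces are disks. A \emph{diagram} is a ribbon graph with one vertex and a marked corner. A diagram with $m$ edges is the same thing as a perfect matching of $\{1,\dots,2m\}$. Let $\U_h$ be the set of diagrams of genus $h$ with one face. They have $2h$ edges, and by \cite{HZ86},
\begin{equation}\label{count}
|\U_h|=\frac{(4h-1)!!}{2h+1},\qquad \log|\U_h|=2h\log h+O(h).
\end{equation}
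The set $\U_0$ consists of the diagram with no edges. A concatenation of one-face diagrams has one face, and genus adds. Together with \eqref{count}, this gives, for $h=h_1+\dots+h_k$,
\begin{equation}\label{add}
0\le\log|\U_h|-\sum_i\log|\U_{h_i}|\le Ch\log 2k.
\end{equation}

Deleting an edge between two distinct faces preserves the genus. So every ribbon graph $G$ has a spanning one-face subgraph of the same genus. By contracting a spanning tree of $G$ and then deleting such edges, we get a one-face diagram of the same genus. We fix one such diagram for each $G$ and call it the \emph{reduction} of $G$.

Let $F$ be any connected spanning subgraph of $G$ whose regular neighborhood has one boundary curve. Collapsing $F$ to a point gives a one-vertex ribbon graph $G/F$. Its half-edges are those of $G\setminus F$, in their cyclic order around $F$. We have $\genus G=\genus F+\genus(G/F)$. Marked corners are chosen by a fixed rule when needed.

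\begin{lemma}\label{fibers}
On ribbon graphs with at most $N$ edges, reduction is at most $C^N$-to-one. On diagrams with at most $N$ edges, the map $(G,F)\mapsto(F,G/F)$ is at most $C^N$-to-one.
\end{lemma}

\begin{proof}
The edges deleted in a reduction are disjoint chords of the single face. They are recovered from the positions of their ends and a noncrossing matching, which gives $C^N$ choices. The contracted tree is recovered in the same way in the dual graph. For the second map, it suffices to record how the half-edges of $G/F$ are interleaved with the sides of $F$.
\end{proof}

\subsection{Moves and sums}

A \emph{move} on a ribbon graph is one of the following, or its inverse:
\begin{itemize}
\item deleting a set of edges, so that the graph stays connected and keeps its genus;
\item contracting a forest.
\end{itemize}
The \emph{size} of the move is the total degree of the faces, or of the vertices, that are merged.

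Let $\Sigma(G)$ be the barycentric subdivision of $G$. It has four triangles for each edge of $G$. We make these four triangles into a unit square, so that $\Sigma(G)$ is also a Riemann surface.

\begin{lemma}\label{movepach}
A move of size $N$ changes $\Sigma(G)$ by $O(N)$ Pachner moves. These take place in the merged faces, or in the dual faces of the merged vertices.
\end{lemma}

\begin{proof}
For a deletion, apply Lemma \ref{disk} to each new face. A contraction is a deletion in the dual graph, which has the same barycentric subdivision.
\end{proof}

To form the \emph{sum} $G_1\#\cdots\#G_k$, take a central vertex with $k$ loops side by side, called \emph{petals}. Put $G_i$ inside the $i$th petal and join a corner of $G_i$ to the center by an edge, called its \emph{bridge}. For a diagram we use the marked corner. If $P$ is a list of graphs, then $G\#P$ denotes the sum of $G$ and all the entries of $P$.

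An \emph{operation of size $N$} is one of the following, or its inverse, where $G$ is a summand with at most $N$ edges:
\begin{enumerate}
\item changing the position of $G$ in the sum, or the corner at which it is attached;
\item applying a move to $G$;
\item replacing $G$ by the two summands $F$ and $G/F$.
\end{enumerate}

\begin{lemma}\label{ops}
In a sum with $k$ summands, an operation of size $N$ can be carried out by $O(1)$ moves of size $O(N+k)$.
\end{lemma}

\begin{proof}
Case (2) is immediate. To reposition a petal, split it off the center along a new edge, draw a second edge to the desired position, delete the first edge and contract the second. These moves have size $O(k)$. To change the corner, delete edges until $G$ has one face, draw the new bridge, delete the old bridge, and restore the edges.

For (3), add to the graph the boundary curve $c$ of a neighborhood of $F$. It crosses each half-edge outside $F$ once. Delete all but one of the segments between $F$ and $c$, delete one edge of $c$, and contract the rest of $c$. This leaves $F$ and $G/F$ joined by an edge. Reattach them to the center as above, draw a petal around each, and delete the old petal.
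\end{proof}

\begin{lemma}\label{cut}
Let $g=g_1+\dots+g_k$. There is a map $w\mapsto(w_1,\dots,w_k)$ from $\U_g$ to $\prod\U_{g_i}$, with fibers of size at most $\exp(Cg\log2k)$, such that $w$ is turned into $w_1\#\cdots\#w_k$ by $O(k)$ operations of total size $O(g\log2k)$. A concatenation of $k$ one-face diagrams can be split into its factors within the same bounds.
\end{lemma}

\begin{proof}
Deleting an edge of a one-face diagram lowers the genus by one and creates two faces. Deleting an edge between them restores a single face. So $w$ has a one-face subdiagram $F$ of any smaller genus, and $w/F$ also has one face. Split the index set in half, cut $w$ accordingly, and recurse. There are $O(\log 2k)$ levels, each of total genus $g$. Apply Lemma \ref{fibers} at each level. For a concatenation, let $F$ consist of the first half of the factors.
\end{proof}

\subsection{Entropy}

Let $V=(V_1,\dots,V_k)$ be a random list of one-face diagrams, whose genera may be random. With $H$ denoting Shannon entropy, the \emph{deficit} of $V$ given a random variable $Z$ is
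$$\df(V\mid Z)=\EE\sum_i\log|\U_{\genus V_i}|-H(V\mid Z).$$
We write $\df(V)$ when $Z$ is constant. Deficit obeys the chain rule and increases under further conditioning. It is nonnegative if $Z$ determines the genera.

\section{Moves and the Weil--Petersson metric}

The squared Weil--Petersson norm of a tangent vector is the infimum of $\int|\mu|^2\,dA$ over the Beltrami differentials $\mu$ representing it. Here $dA$ is hyperbolic area. We often use the Schwarz lemma in the following form. At the center of an immersed flat disk of radius $r$, the hyperbolic length element is at most $2/r$ times the flat one.

\subsection{Energy and cylinders}

\begin{lemma}\label{energy}
Let $X,Y\in\M_g$. Suppose that $f:X\to Y$ is homotopic to an orientation preserving homeomorphism and has energy $\mathcal E=\frac12\int|df|^2$ for the hyperbolic metric of $Y$. Then $\dwp(X,Y)\le2\sqrt{\mathcal E}$.
\end{lemma}

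\begin{proof}
We may replace $f$ by the harmonic map in its class, which minimizes energy. Let $\Phi$ be its Hopf differential and let $\sigma|dz|^2$ be the hyperbolic metric of $X$. By Wolf \cite{Wolf89}, there is a smooth path $Y_t$, $-\infty<t\le0$, from $X$ to $Y$, such that the harmonic map $X\to Y_t$ has Hopf differential $e^t\Phi$. Its holomorphic and antiholomorphic energy densities satisfy
$$\mathcal H>\mathcal L,\qquad \mathcal H\mathcal L=e^{2t}|\Phi|^2/\sigma^2,\qquad \Delta\log\mathcal H=2\mathcal H-2\mathcal L-2.$$
Put $\rho=\mathcal H+\mathcal L$, $u=\frac12\log(\mathcal H/\mathcal L)$ and $v=-\partial_tu=1-\partial_t\log\mathcal H$. The function $v$ is smooth, and $u=+\infty$ at the zeros of $\Phi$. The equations give
$$\Delta u=2\rho\tanh u\quad\text{off the zeros of }\Phi,\qquad \Delta v=2\rho(v-\tanh u).$$

We claim that $0\le v\le2\sqrt u$. The lower bound follows by looking at a minimum of $v$. For the upper bound, $\Delta(2\sqrt u)\le\Delta u/\sqrt u\le2\rho\sqrt u$. At a positive maximum of $v-2\sqrt u$ we would therefore have
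$$0\ge\Delta(v-2\sqrt u)\ge2\rho(v-\tanh u-\sqrt u)>2\rho(\sqrt u-\tanh u)\ge0,$$
a contradiction.

The Beltrami coefficient of $X\to Y_t$ has modulus $e^{-u}$, and its argument does not depend on $t$. So the velocity at $Y_t$ is represented by a differential of modulus $v/(2\sinh u)$. The area form of $Y_t$ is $2e^t|\Phi|\sinh u$. Hence the squared speed is at most
$$\int\frac{v^2}{2\sinh u}\,e^t|\Phi|\le2e^t\int|\Phi|\le e^t\mathcal E.$$
Take square roots and integrate over $t$.
\end{proof}

\begin{lemma}\label{cyl}
Let $X_1\in\M_g$ contain flat cylinders of height $1$, with disjoint interiors and total circumference $\ell$. Let $X_y$ be obtained by lengthening them to height $y$. The path $(X_y)_{y\ge1}$ has Weil--Petersson length at most $C\sqrt\ell$.
\end{lemma}

\begin{proof}
The velocity is represented by a differential of modulus at most $C/y$ supported on the middle thirds of the cylinders. By the Schwarz lemma, these have hyperbolic area at most $C\ell/y$. So the speed is at most $C\sqrt\ell\,y^{-3/2}$.
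\end{proof}

\begin{lemma}\label{filling}
Suppose that one ribbon graph $G$ of genus $g$ embeds in both $X\in\M_g$ and $Y\in\M_g$ with total hyperbolic length at most $\ell$. Then $\dwp(X,Y)\le C\sqrt{\ell+g}$.
\end{lemma}

\begin{proof}
After a small perturbation, the edges are piecewise geodesic. Give each edge of $G$ the sum of its two lengths. Attach a half-infinite flat cylinder to each boundary cycle of this metric graph and fill in the punctures. Call the resulting surface $X_\infty$.

Let $X_y$ be obtained by truncating the cylinders at height $y$ and capping them with the faces of $X$, glued at constant speed along each edge. The gluings are bi-Lipschitz, so $X_y$ has a well defined conformal structure. Collapsing the cylinders gives a map $X_1\to X$. It is conformal on the faces and $1$-Lipschitz on the cylinders, so its energy is at most $C(g+\ell)$. By Lemmas \ref{energy} and \ref{cyl}, $\dwp(X,X_y)\le C\sqrt{\ell+g}$ for all $y\geq1$.

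There is a homeomorphism $X_\infty\to X_y$ which is conformal below height $y-1$ and whose dilatation is bounded independently of $y$. Its Beltrami coefficient tends to $0$ almost everywhere, so $X_y\to X_\infty$. The same argument applies to $Y$, with the same limit.
\end{proof}

\subsection{The effect of a move}

\begin{lemma}\label{wpmove}
Let $g\ge2$.
\begin{enumerate}
\item If genus $g$ ribbon graphs $G,G'$ with at most $N$ edges differ by a move, then $\dwp(\Sigma(G),\Sigma(G'))\le C\sqrt N$.
\item If $S$ is a genus $g$ triangulated surface with $T$ triangles and $1$-skeleton $G$, then $\dwp(S,\Sigma(G))\le C\sqrt T$.
\item Let $G,G'$ be sums of genus $g$ with $O(g)$ edges, which differ only in one summand of genus $s$, where $2\le s<g$. Then
$$\dwp(\Sigma(G),\Sigma(G'))\le C\sqrt g+C\sqrt s\log s.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The medial graph of $G$ is formed by the midlines of the squares of $\Sigma(G)$. It stays a definite distance from the cone points, so its hyperbolic length is $O(N)$. Deleting or contracting an edge of $G$ smooths the corresponding crossing of the medial graph. So the medial graph of the smaller of $G,G'$ has length $O(N)$ in both surfaces, and (1) follows from Lemma \ref{filling}. For (2), draw the medial graph in $S$ by joining midpoints of sides.

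For (3), insert a flat cylinder of height $y$ along the petal of the summand. When $y=1$, the medial graph still embeds with length $O(g)$, since it need cross the cylinder only $O(1)$ times. Let $y\to\infty$. By Lemmas \ref{filling} and \ref{cyl}, $\Sigma(G)$ is within $C\sqrt g$ of a nodal surface in the stratum $\M_{g-s,1}\times\M_{s,1}$ of the Weil--Petersson completion. The same holds for $\Sigma(G')$, and the two nodal surfaces have the same first component. The stratum carries the product metric \cite{Mas76}, and $\diam\M_{s,1}\le C\sqrt s\log s$ by \cite{CP12}.
\end{proof}

\section{Randomizing with borrowed handles}

\subsection{Networks of switches}

Fix integers $t\ge h\ge1$ and put $n=4h$. A \emph{wiring} is a sequence $W=((a_r,b_r))_{r=1}^t$ of ordered pairs of distinct elements of $\{1,\dots,n\}$. Let $\tau_r$ be the transposition $(a_r\,b_r)$. For $\beta\in\{0,1\}^t$, put
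$$\pi=\pi(W,\beta)=\tau_t^{\beta_t}\cdots\tau_1^{\beta_1}.$$
Permutations act on the perfect matchings of $\{1,\dots,n\}$.

We build a graph from $W$. Take a vertex $o$ with half-edges $1,\dots,n$ in cyclic order, and further vertices $v_1,\dots,v_t$, called \emph{switches}. Track $a$ leaves $o$ along half-edge $a$, passes in increasing order through those $v_r$ with $a\in\{a_r,b_r\}$, and ends in a loose half-edge. The cyclic order at $v_r$ is
$$(\text{in }a_r,\ \text{out }a_r,\ \text{in }b_r,\ \text{out }b_r).$$
Discarding the loose ends gives a ribbon graph $Y(W)$. Joining them according to a matching $M$ gives a ribbon graph $Y(W,M)$.

Let $\Xi$ be the set of sequences of $t$ ordered pairs of distinct elements of $\{1,\dots,2n\}$ of equal parity. Each $\xi\in\Xi$ defines a diagram with edges $1,\dots,t$, as follows. Label the two ends of edge $r$ by the $r$th pair. Order all the ends by label, breaking ties by increasing $r$ for odd labels and by decreasing $r$ for even labels. Let $R(\xi)$ be the reduction of this diagram. Its genus is at most $t/2$.

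\begin{lemma}\label{network}
For each $P\in\U_h$ there is a bijection $(W,\beta)\mapsto\xi$ onto $\Xi$ such that $P\#R(\xi)$ is turned into $Y(W,\pi P)$ by $O(1)$ operations of size $O(t)$. If $\xi$ is uniform, then $\df(R(\xi))\le Ct\log(2t/h)$.
\end{lemma}

\begin{proof}
In $Y(W,\pi P)$, split each switch into two trivalent vertices joined by an edge, called a rung. If $\beta_r=0$, keep each incoming half-edge with the outgoing half-edge of the same track. If $\beta_r=1$, keep it with that of the other track. Both splittings respect the cyclic order. Without the rungs, the graph consists of $n$ strands leaving $o$, and strand $i$ ends on track $\pi(i)$. So it is a subdivision $F$ of $P$.

The boundary of $F$ is a single curve. It runs along the $2n$ sides of the strands, alternately away from $o$ and towards $o$. Number the sides $1,\dots,2n$ in this order, so that the odd ones run away from $o$. From the cyclic order at $v_r$, the two ends of the $r$th rung lie on sides of equal parity, and the two values of $\beta_r$ give opposite parities. Let $\xi$ record these pairs of sides. Given the earlier switches, the choice of $(a_r,b_r,\beta_r)$ is equivalent to the choice of an ordered pair of strands and a parity. So $(W,\beta)\mapsto\xi$ is a bijection. Collapsing $F$ gives exactly the diagram defined by $\xi$. Cutting along $F$, contracting $F$ to $P$ and reducing the other summand proves the first claim.

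We recover $\xi$ from its diagram by specifying the numbering of the edges, their orientations, and the number of ends with each label. With Lemma \ref{fibers}, this shows that $R$ is at most $C^tt!$-to-one. Since $|\Xi|=(2n(n-1))^t$, we get $H(R(\xi))\ge2t\log h-t\log t-Ct$. Now use \eqref{count}.
\end{proof}

The point of Lemma \ref{network} is that the function $R$ does not depend on $P$.

\subsection{Entropy gain}

Let $P$ be a random element of $\U_h$, and let $(W,\beta)$ be uniform and independent of $P$. Define the \emph{gain}
$$\gamma_P(t)=H(\pi P\mid W)-H(P).$$
There are $(4h-1)!!$ matchings in all, so \eqref{count} gives
\begin{equation}\label{gainbound}
\gamma_P(t)\le\df(P)+\log(2h+1).
\end{equation}
For matchings $M,M'$, let $d(M,M')$ be the number of pairs of $M$ not in $M'$. Let $\bar d$ be the associated Wasserstein distance between laws, and let $u$ be the uniform law on all matchings.

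\begin{lemma}\label{gain}
The gain is nonnegative and nondecreasing in $t$. If $p_t$ is the conditional law of $\pi P$ given $W$, then
$$\EE\,\bar d(p_t,u)\le Ch\sqrt{\gamma_P(t)/t}.$$
\end{lemma}

\begin{proof}
For a law $p$, let $\delta(p)$ be the average of the total variation distance $\|p-\tau p\|$ over all transpositions $\tau$. Moving excess mass from $M$ to $\tau M$ shows that $\bar d(p,\tau p)\le2\|p-\tau p\|$.

A uniform permutation $\sigma$ can be written as $\sigma_1\cdots\sigma_n$, where each $\sigma_i$ is a transposition or the identity. Conjugate all the factors by one independent uniform permutation. Then each $\sigma_i$, when it is a transposition, is a uniform one. Permutations act by isometries, so convexity and the triangle inequality give
\begin{equation}\label{invariance}
\bar d(p,u)\le\EE\,\bar d(p,\sigma p)\le\sum_i\EE\,\bar d(p,\sigma_ip)\le2n\,\delta(p).
\end{equation}

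Let $p_0$ be the law of $P$, so that $p_r=\frac12(p_{r-1}+\tau_rp_{r-1})$. The difference $H(p_r)-H(p_{r-1})$ is the mean of the relative entropies of $p_{r-1}$ and $\tau_rp_{r-1}$ with respect to $p_r$. By Pinsker's inequality it is at least $\frac12\|p_{r-1}-\tau_rp_{r-1}\|^2$. This proves the first claim. Since $\tau_r$ is independent of $p_{r-1}$, it also gives
$$\sum_{r=0}^{t-1}\EE\,\delta(p_r)^2\le2\gamma_P(t).$$
So $\EE\,\delta(p_r)\le\sqrt{2\gamma_P(t)/t}$ for some $r<t$. By convexity, $\bar d(p_t,u)\le\bar d(p_r,u)$. Now apply \eqref{invariance}.
\end{proof}

\begin{lemma}\label{faces}
The number $f$ of faces of $Y(W)$ is at most $n$. For uniform $W$ we have $\EE f\le C\sqrt n$.
\end{lemma}

\begin{proof}
A face runs from $o$ to the end of a track, and then returns to $o$, changing track at every switch. So $f$ is the number of cycles in the product of an $n$-cycle and $t$ independent uniform transpositions.

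Multiply by the transpositions one at a time, and let $x_r$ count the cycles of length at most $\sqrt n$ after $r$ steps. This count increases only when such a cycle is split off. That has probability at most $C/\sqrt n$, and the increase is at most $2$. The count decreases whenever such a cycle merges with another cycle, which has probability at least $x_r/2n$. Hence
$$\EE x_{r+1}\le(1-1/2n)\,\EE x_r+C/\sqrt n.$$
Since $x_0=0$, we get $\EE x_r\le C\sqrt n$ for all $r$. There are at most $\sqrt n$ longer cycles.
\end{proof}

\subsection{Exchanging one piece}

The next lemma replaces $P$ by a uniform diagram $Q$. It consumes a diagram $E'$ and leaves behind a diagram $E$. The law of the handles $R(\xi)$ is unchanged.

\begin{lemma}\label{exchange}
Let $P$ be a random element of $\U_h$. There are a random variable $Z$ and random triples $(P,\xi,E)$ and $(Q,\xi',E')$, with $E,E'$ one-face diagrams, such that:
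\begin{enumerate}
\item $\xi$ is uniform in $\Xi$ and independent of $P$, the pair $(Q,\xi')$ is uniform in $\U_h\times\Xi$, and the two triples are conditionally independent given $Z$;
\item $P\#R(\xi)\#E'$ is turned into $Q\#R(\xi')\#E$ by $O(1)$ operations of size $O(t)$;
\item $\genus E'\le2h$ and $\EE\genus E'\le Ch\sqrt{(\gamma_P(t)+\log(2h+1))/t}$;
\item $\df(E\mid Z)\le\df(P)-\gamma_P(t)+Ch$ and $\df(E'\mid Z)\le Ch$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be uniform in $\U_h$. Take triples $(P,W,\beta)$ and $(Q,W,\beta')$ with the same $W$. In each triple the entries are independent, and $W,\beta,\beta'$ are uniform. Lemma \ref{network} gives $\xi$ and $\xi'$ with the laws required in (1). Put $M=\pi(W,\beta)P$ and $M'=\pi(W,\beta')Q$. Given $W$, couple the two triples so as to minimize the mean of $d(M,M')$. By Lemma \ref{gain}, and \eqref{gainbound} applied to $Q$,
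\begin{equation}\label{ham}
\EE\,d(M,M')\le Ch\sqrt{(\gamma_P(t)+\log(2h+1))/t}.
\end{equation}

Choose a spanning one-face subgraph $F_0$ of $Y(W)$ with the same genus as $Y(W)$, depending only on $W$. Put
$$J=Y(W,M)/F_0,\qquad J'=Y(W,M')/F_0.$$
These diagrams have $2h+f-1\le6h$ edges. They are matchings of the same ordered set, which depends only on $W$, and they differ in $d(M,M')$ edges. Their common edges form a diagram. Let $F_1$ be a one-face subdiagram of it with the same genus. Let $E$ and $E'$ be the reductions of $J/F_1$ and $J'/F_1$, and let $Z=(W,F_1)$, with $F_1$ regarded as an abstract diagram.

Deleting an edge lowers the genus by at most one. So $\genus E'\le d(M,M')$, and \eqref{ham} gives (3).

By Lemma \ref{network}, $O(1)$ operations of size $O(t)$ take $P\#R(\xi)$ to $F_0\#F_1\#E$, and take $Q\#R(\xi')$ to $F_0\#F_1\#E'$. Both $F_0$ and $F_1$ are functions of $Z$. We now change the coupling so that the two triples in the statement are conditionally independent given $Z$, keeping the joint law of each triple with $Z$. Then (1), (2) and (3) all hold.

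It remains to prove (4). Given $W$, the diagram $J$ determines $M$, so $H(J\mid W)=H(P)+\gamma_P(t)$. By Lemma \ref{fibers}, $(F_1,E)$ determines $J$ up to $C^h$ choices. Therefore
$$H(E\mid Z)\ge H(P)+\gamma_P(t)-H(F_1)-Ch.$$
Also $H(F_1)\le\EE\log|\U_{\genus F_1}|+Ch$. Since $\genus F_1+\genus E=\genus J$, inequality \eqref{add} gives
$$\df(E\mid Z)\le\EE\log|\U_{\genus J}|-H(P)-\gamma_P(t)+Ch.$$
Now $\genus J\le h+f/2$. By \eqref{count} and Lemma \ref{faces},
$$\EE\log|\U_{\genus J}|\le\log|\U_h|+\log(3h)\,\EE f+Ch\le\log|\U_h|+Ch.$$
This proves the bound for $E$. The same argument applies to $E'$, with $\df(Q)=0$ and $\gamma_Q(t)\ge0$.
\end{proof}

\subsection{Reusing the handles}

\begin{lemma}\label{block}
Let $0<\varepsilon\le1$ and suppose that $\log(2h+1)\le\varepsilon^2h$. Let $P=(P_1,\dots,P_B)$ be a random element of $\U_h^B$ with deficit $\Delta$. Then there are a number $\Gamma\ge0$, a uniform $Q\in\U_h^B$, and random lists $V^{\rm in},V^{\rm out}$ of $B+1$ one-face diagrams, such that:
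\begin{enumerate}
\item $P\#V^{\rm in}$ is turned into $Q\#V^{\rm out}$ by $O(B)$ operations, each of size $O(Bh)$, and of total size $O(Bh+\Gamma/\varepsilon^2)$;
\item $\df(V^{\rm in}\mid P)+\df(V^{\rm out}\mid Q)\le\Delta-\Gamma+CBh\log2B$;
\item the total genus of $V^{\rm in}$ is at most $2h+\Delta/(\varepsilon^2B)+U$, where $0\le U\le2Bh$ and $\EE U\le C\varepsilon Bh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma_j(t)$ be the gain of the conditional law of $P_j$ given $P_{>j}$, averaged over $P_{>j}$. Put $\gamma(t)=\sum_j\gamma_j(t)$. By \eqref{gainbound} and the chain rule, $\gamma(t)\le\Delta+\varepsilon^2Bh$. Let $t\ge h$ be the least integer with
$$\gamma(t)\le\varepsilon^2Bt.$$
Then $t\le2h+\Delta/(\varepsilon^2B)$. If $t>h$, then $\gamma(t)\ge\gamma(t-1)>\varepsilon^2B(t-1)$. So in every case
\begin{equation}\label{paid}
Bt\le Bh+2\gamma(t)/\varepsilon^2.
\end{equation}

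If $t>Bh$, take $Q$ independent of $P$, and put $\Gamma=U=0$, $V^{\rm in}=Q$ and $V^{\rm out}=P$, adding an empty diagram to each list. All the claims hold. So assume $t\le Bh$, and put $\Gamma=\gamma(t)$.

Let $\xi_1$ be uniform and independent of $P$. For $j=1,\dots,B$, apply Lemma \ref{exchange} to the conditional law of $P_j$ given $P_{>j}$. Using fresh randomness each time, first sample $(E_j,Z_j)$ given $(P_j,\xi_j,P_{>j})$. Then sample $(Q_j,\xi_{j+1},E_j')$ given $(Z_j,P_{>j})$. By induction, $(Q_1,\dots,Q_j,\xi_{j+1})$ is uniform and independent of $P_{>j}$. So the lemma applies at the next step, and $(Q,\xi_{B+1})$ is uniform. Put
$$V^{\rm in}=(R(\xi_1),E_1',\dots,E_B'),\qquad V^{\rm out}=(R(\xi_{B+1}),E_1,\dots,E_B).$$

Claim (1) follows from Lemma \ref{exchange}(2) and \eqref{paid}. For (3), take $U=\sum_j\genus E_j'$. Lemma \ref{exchange}(3) and Jensen's inequality give
$$\EE U\le CBh\sqrt{\frac{\gamma(t)}{Bt}+\frac{\log(2h+1)}t}\le C\varepsilon Bh.$$

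For (2), recall that $E_j'$ was sampled from $(Z_j,P_{>j})$ with fresh randomness. Hence
$$H(E_j'\mid P,\xi_1,E'_{<j})\ge H(E_j'\mid Z_j,P_{>j}).$$
Likewise, $Q_{\ge j}$, $\xi_{B+1}$ and $E_{>j}$ are generated from $(Z_j,P_{>j})$ with fresh randomness, while $Q_{<j}$ is independent of $(E_j,Z_j,P_{>j})$. Hence
$$H(E_j\mid Q,\xi_{B+1},E_{>j})\ge H(E_j\mid Z_j,P_{>j}).$$
Sum the bounds of Lemma \ref{exchange}(4) over $j$ using the chain rule. By Lemma \ref{network}, each of $R(\xi_1)$ and $R(\xi_{B+1})$ contributes at most $CBh\log2B$ more.
\end{proof}

\subsection{Reduction to smaller genus}

Let $g$ be large, let $1/\log g\le\eta\le1/4$, and let $L,B$ be positive integers with $LB\le\log^4g$. Put
$$h=\left\lfloor\frac{(1-\eta)g}{LB}\right\rfloor,\qquad s=g-LBh,\qquad \lambda=\log(2LB).$$
Then $\eta g\le s\le2\eta g$.

\begin{prop}\label{round}
Let $w$ be a random element of $\U_g$. There are random $P,Q\in\U_h^{LB}$ with $Q$ uniform, random $A_0,A_1,A_2\in\U_s$, an event $\mathcal G$ and a number $\Gamma\ge0$ with the following properties.
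\begin{enumerate}
\item The diagram $w$ is turned into $A_0\#P$, and on $\mathcal G$ the sum $A_1\#P$ is turned into $A_2\#Q$. This takes $O(LB)$ moves between graphs with $O(g)$ edges. The expected total size of the moves is at most $C(\lambda g+\Gamma/\eta^2)$.
\item $\df(A_0\mid P)+\df(A_1\mid P)+\df(A_2\mid Q)\le\df(w)-\Gamma+C\lambda g$.
\item The probability that $\mathcal G$ fails is at most
$$\min\left\{\frac18,\frac C{\eta^2L}\right\}+\frac{C(\df(w)/g+\lambda)}{\eta^3B}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Cut $w$ into $(A_0,P)$ by Lemma \ref{cut}. That lemma and \eqref{add} give
\begin{equation}\label{first}
\df(A_0\mid P)+\df(P)\le\df(w)+C\lambda g.
\end{equation}
Group $P$ into blocks $P^1,\dots,P^L$ of $B$ pieces each. Let $\varepsilon=c\eta$, where $c>0$ is a small universal constant. For each $i$, apply Lemma \ref{block} to the conditional law of $P^i$ given $P^{>i}$, using independent extra randomness for different blocks. This gives $Q^i$, $V_i^{\rm in}$, $V_i^{\rm out}$ and $U_i$, along with numbers $\Delta_i$ and $\Gamma_i$ which depend on $P^{>i}$. Let $Q$, $V^{\rm in}$ and $V^{\rm out}$ be the combined lists, and let $\Gamma=\sum_i\EE\Gamma_i$. Note that $\sum_i\EE\Delta_i=\df(P)$.

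Given all the variables of the later blocks, the law of those of block $i$ depends only on $P^{>i}$. So $Q$ is uniform, and
$$H(V^{\rm out},Q)\ge\sum_iH(V_i^{\rm out},Q^i\mid P^{>i}).$$
Also $H(V^{\rm in}\mid P)=\sum_iH(V_i^{\rm in}\mid P^{\ge i})$. Therefore Lemma \ref{block}(2) gives
\begin{equation}\label{second}
\df(V^{\rm in}\mid P)+\df(V^{\rm out}\mid Q)\le\df(P)-\Gamma+C\lambda g.
\end{equation}

Operations preserve genus, so $V^{\rm in}$ and $V^{\rm out}$ have the same total genus $s'$. Let $\mathcal G$ be the event $s'\le s$. On $\mathcal G$, choose a fresh uniform $F\in\U_{s-s'}$. Let $A_1$ be the concatenation of $V^{\rm in}$ and $F$, and let $A_2$ be that of $V^{\rm out}$ and $F$. Off $\mathcal G$, let $A_1$ and $A_2$ be fresh uniform elements of $\U_s$.

On $\mathcal G$, we split $A_1$ into its factors, treat the blocks in turn, and assemble $A_2$. There are always $O(LB)$ summands, and $(LB)^2\le g$. So (1) follows from Lemmas \ref{ops}, \ref{cut} and \ref{block}(1).

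For (2), condition further on the list of genera of $V^{\rm in}$. This list has entropy at most $CLB\log g\le Cg$. It determines $\mathcal G$ and makes the conditional deficits of $V^{\rm in}$ nonnegative. On $\mathcal G$ it allows $V^{\rm in}$ and $F$ to be read off from $A_1$. So \eqref{add} gives
$$\df(A_1\mid P)\le\df(V^{\rm in}\mid P)+C\lambda g.$$
In the same way, $\df(A_2\mid Q)\le\df(V^{\rm out}\mid Q)+C\lambda g$. Combine these with \eqref{first} and \eqref{second}.

For (3), Lemma \ref{block}(3) gives
$$s'\le\sum_i\left(2h+\frac{\Delta_i}{\varepsilon^2B}\right)+\sum_iU_i.$$
By \eqref{first} and Markov's inequality, the first sum exceeds $\eta g/2$ with probability at most $C(\df(w)/g+\lambda)/(\eta^3B)$. If $c$ is small, the conditional mean of $U_i$ given the later blocks is at most $\eta g/(16L)$. So the second sum exceeds $\eta g/2$ with probability at most $1/8$. Moreover, subtracting these conditional means leaves martingale differences, in decreasing order of $i$, bounded by $2g/L$. Chebyshev's inequality then gives the bound $C/(\eta^2L)$.
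\end{proof}

\section{Large sets of diagrams are close}

Say that a function $\kappa\ge0$ on $\U_g\times\U_g$ has \emph{profile} $\Psi$ if $\Psi$ is nondecreasing and the following holds for all $D\ge0$. Whenever $\cA,\cA'\subset\U_g$ satisfy
\begin{equation}\label{large}
|\cA|\,|\cA'|\ge e^{-D}|\U_g|^2,
\end{equation}
there are $w\in\cA$ and $w'\in\cA'$ with $\kappa(w,w')\le\Psi(D)$. Throughout this section, $K=1+D/g$.

\subsection{From sets to couplings}

\begin{lemma}\label{greedy}
Let $\kappa$ have profile $\Psi$, and let $w,w'$ be random elements of $\U_g$.
\begin{enumerate}
\item If every value of $w$ and of $w'$ has probability at most $e^D/|\U_g|$, then in some coupling $\kappa(w,w')\le\Psi(2D+2g)$ with probability at least $1-e^{-g}$.
\item If $\Psi$ is concave, then in some coupling $\EE\kappa(w,w')\le\Psi(\df(w)+\df(w')+Cg)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Build the coupling greedily. At each step, choose a pair of diagrams which both have unmatched mass, and match as much of it as possible. Let $r$ be the total unmatched mass on each side before the step.

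In (1), each side has at least $re^{-D}|\U_g|$ diagrams with unmatched mass. So while $r\ge e^{-g}$, we can choose a pair with $\kappa\le\Psi(2D+2g)$.

In (2), let $p$ be the law of $w$, and call $\ell(x)=\lceil\log^+(|\U_g|p(x))\rceil$ the level of $x$. Define $\ell'$ likewise for $w'$. There are $\Lambda\le Cg^2$ possible levels, and $\EE\ell(w)\le\df(w)+2$. On each side, some level $\ell$ carries unmatched mass at least $r/\Lambda$. This mass is spread over at least $re^{-\ell}|\U_g|/\Lambda$ diagrams. So we can choose a pair with
$$\kappa(x,y)\le\Psi\big(\ell(x)+\ell'(y)+2\log(\Lambda/r)\big).$$
Under the resulting coupling, the mean of $\log(1/r)$ is at most $\int_0^1\log(1/r)\,dr=1$. Apply Jensen's inequality.
\end{proof}

\subsection{Weil--Petersson distance}

\begin{theorem}\label{wpsets}
For $g\ge2$, the function $\dwp(\Sigma(w),\Sigma(w'))$ has profile
$$\Psi(D)=C(K/\log g)^{1/8}\sqrt g\log g.$$
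\end{theorem}

\begin{proof}
Let $\delta=C_1(K/\log g)^{1/8}$, with $C_1$ a large constant. If $\delta>1/2$, the diameter bound of \cite{CP12} suffices. Otherwise $g$ is large, and we take $\eta=\delta^2$, $L=1$ and $B=\lceil\delta\log g\rceil$. Then
$$\eta^3B\ge C_1^7\max\{K,(\log g)^{1/8}\}.$$
Apply Proposition \ref{round} to uniform elements $w\in\cA$ and $w'\in\cA'$, using primes for the second application. For $C_1$ large, each of $\mathcal G,\mathcal G'$ fails with probability at most $1/4$. Both $Q$ and $Q'$ are uniform, so we may take $Q=Q'$. On $\mathcal G\cap\mathcal G'$ we have a chain
\begin{equation}\label{chain}
w\sim A_0\#P\ \Rightarrow\ A_1\#P\sim A_2\#Q\ \Rightarrow\ A_2'\#Q\sim A_1'\#P'\ \Rightarrow\ A_0'\#P'\sim w'.
\end{equation}
Here $\sim$ denotes the moves of Proposition \ref{round}(1), and $\Rightarrow$ replaces one summand of genus $s\le2\eta g$. By Lemma \ref{wpmove}, the total distance is at most
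$$CB\sqrt g+C\sqrt{\eta g}\log g\le C\delta\sqrt g\log g.\qedhere$$
\end{proof}

\subsection{Pachner distance}

Place $w\in\U_g$ in a petal, and let $\Sigma^\circ(w)$ be the part of the barycentric subdivision inside the petal. It is a triangulated surface with one boundary component. Let $\cost(w,w')$ be the least number of Pachner moves from $\Sigma^\circ(w)$ to $\Sigma^\circ(w')$, keeping the boundary fixed. In any sum, a summand $w$ can be replaced by $w'$ with $\cost(w,w')$ Pachner moves.

\begin{theorem}\label{pachsets}
There are universal constants $a,b$ such that, for all $g\ge1$, the function $\cost$ on $\U_g\times\U_g$ has profile
$$\Psi_g(D)=aD+b\sqrt{g(D+g)}.$$
In particular, it has profile $C(D+g)$.
\end{theorem}

\begin{proof}
We will choose a small constant $\eta$, then $a$, then $b$. We use induction on $g$. For $g$ below a threshold depending on $\eta$, it suffices to take $b$ large.

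Let $g$ be above the threshold. We may assume equality in \eqref{large}, so $K\le C\log g$. Take
$$L=\lceil C_1K/\eta^2\rceil,\qquad B=\lceil C_1K^2/\eta^4\rceil,$$
with $C_1$ a large universal constant. Then $LB\le\log^4g$ and $\lambda\le C\log(1/\eta)\sqrt K$. Apply Proposition \ref{round} to uniform elements $w\in\cA$ and $w'\in\cA'$, whose deficits add up to $D$. Each of $\mathcal G,\mathcal G'$ fails with probability at most $1/(4K)$.

We use the chain \eqref{chain} again. By induction and Lemma \ref{greedy}(2) in genus $s$, we couple $A_0$ with $A_1$ given $P$, then $A_2$ with $A_2'$ given $Q=Q'$, and then $A_1'$ with $A_0'$ given $P'$. These couplings link consecutive parts of a chain, so they can be realized together while keeping the joint law of each part marked $\sim$. Let $D_1,D_2,D_3\ge0$ be the sums of the conditional deficits for the three pairs. By Proposition \ref{round}(2),
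$$D_1+D_2+D_3\le D-\Gamma-\Gamma'+C\lambda g.$$
Since $\Psi_s$ is concave and $s\le2\eta g$, the three replacements have expected total cost at most
$$\sum_{i=1}^3\Psi_s(D_i+Cs)\le a(D-\Gamma-\Gamma')+Ca\lambda g+Cb\sqrt{\eta\log(1/\eta)}\;g\sqrt K.$$
Fix $\eta$ so that the last term is at most $\frac b4g\sqrt K$.

Carry out the whole chain inside one further petal. This changes the size of each move marked $\sim$ by $O(1)$, and does not affect the three replacements. By Lemma \ref{movepach} and Proposition \ref{round}(1), the parts marked $\sim$ have expected cost at most $C\lambda g+C(\Gamma+\Gamma')/\eta^2$. Fix $a\geq 1$ larger than the coefficient of $\Gamma+\Gamma'$ here. The gains then cancel, and
$$\EE\big[\cost(w,w')\,1_{\mathcal G\cap\mathcal G'}\big]\le aD+\left(Ca\log(1/\eta)+\frac b4\right)g\sqrt K.$$
The event $\mathcal G\cap\mathcal G'$ has probability at least $1-1/(2K)$. So some pair $(w,w')$ has cost at most $1+1/K$ times the right side. Since $D/K\le g$, this is at most
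$$aD+\left(Ca\log(1/\eta)+\frac b2\right)g\sqrt K.$$
For $b$ large, this is at most $aD+bg\sqrt K=\Psi_g(D)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{From surfaces to diagrams}

For a genus $g$ triangulated surface $S$ with at most $T$ triangles, let $w(S)\in\U_g$ be the reduction of its $1$-skeleton. By Lemma \ref{fibers}, this map is at most $C^T$-to-one. By Lemma \ref{wpmove},
\begin{equation}\label{Sw}
\dwp(S,\Sigma(w(S)))\le C\sqrt T.
\end{equation}
We can pass from $S$ to its barycentric subdivision in $O(T)$ Pachner moves: subdivide each triangle into three, then retriangulate the quadrilateral around each original edge. By Lemma \ref{movepach}, another $O(T)$ Pachner moves lead to $\Sigma^\circ(w(S))$ capped with a fixed disk.

\begin{lemma}\label{ball}
Every Teichm\"uller $1$-ball in $\M_g$ has $\mu_g$-measure at most $C^gg^{-2g}$.
\end{lemma}

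\begin{proof}
By \cite[Section 3]{Vas24}, there is a universal $r_0>0$ with two properties. A $1$-ball is covered by $C^g$ balls of radius $r_0$. The Bers embedding maps each $r_0$-ball in Teichm\"uller space, in a $C$-bi-Lipschitz way, into a normed space of real dimension $6g-6$.

Let $\Omega$ be the unit ball of this space, and normalize Lebesgue measure so that $\Omega$ has measure $1$. The Weil--Petersson norm is at most $C\sqrt g$ times the Teichm\"uller norm. So in each tangent space, $\Omega$ lies in a Euclidean ball of radius $C\sqrt g$, whose volume is at most $C^g$. Hence Weil--Petersson volume has density at most $C^g$. The image of the $r_0$-ball lies in a translate of $C\Omega$, so the ball has volume at most $C^g$. Finally, $\M_g$ has volume at least $C^{-g}g^{2g}$ by \cite{MZ15}.
\end{proof}

Let $\theta(X)$ be the sum of the reciprocal lengths of the simple closed geodesics on $X$ shorter than $1$, and let $\M_g^*=\{\theta\le g\}$. Mirzakhani \cite[Section 4.2]{Mir13} showed that $\int\theta\,d\mu_g\le C$. So $\mu_g(\M_g^*)\ge1-C/g$.

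By Vasudevan's approximation theorem \cite[Theorem 1.2]{Vas24}, every $X$ is within Teichm\"uller distance $1$ of a triangulated surface $S(X)$ with at most $C(g+\theta(X))$ triangles. We take the first such surface in a fixed enumeration. For $X\in\M_g^*$, put $w(X)=w(S(X))$. Lemma \ref{ball} and \eqref{Sw} give, for every $w\in\U_g$,
\begin{equation}\label{Xw}
\mu_g\{X\in\M_g^*:w(X)=w\}\le\frac{C^g}{|\U_g|},\qquad \dwp(X,\Sigma(w(X)))\le C\sqrt g.
\end{equation}

\subsection{Proof of Theorem \ref{main}}

For (1), we may assume that $g$ is large. By \eqref{count}, every value of $w(S)$ has probability at most $e^{D+CT}/|\U_g|$. By \eqref{Xw}, the same holds for $w(X)$ when $X$ is conditioned to lie in $\M_g^*$. Theorem \ref{pachsets} and Lemma \ref{greedy}(1) couple these two diagrams so that their cost is at most $C(D+T)$, except with probability $e^{-g}$. Sample $S$ and $X$ given their diagrams. On the good event, $S$ and $S(X)$ are related by $C(D+T)$ Pachner moves. Removing the conditioning on $X$ loses probability at most $C/g$.

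For (2), Sleator, Tarjan and Thurston \cite{STT92} showed that $r$ steps of a fixed finite set of local rewriting rules produce at most $C^{T+r}$ graphs from a bounded degree graph with $T$ vertices. Apply this to Pachner moves on the dual trivalent ribbon graph. By Lemma \ref{ball}, the set of $X$ with $\Pach(S,X)\le r$ for some value of $S$ has measure at most $e^{-D}C^{T+r+g}$. This is at most $e^{-g}$ when $r\le D/C-CT$, for a suitable $C$. \qed

\subsection{Proof of Theorem \ref{simple}}

Given $w\in\U_g$, triangulate its face by diagonals and then subdivide triangles until there are $T$ of them. The result contains $w$ as a subgraph, and a given triangulation has at most $C^T$ subgraphs with a marked corner. So there are at least $C^{-T}g^{2g}$ surfaces with $T$ triangles and genus $g$. Apply Theorem \ref{main}(1) with $D=CT$. \qed

\subsection{Proofs of Theorems \ref{wp} and \ref{conc}}

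For Theorem \ref{wp}, the diameter bound lets us assume that $g$ is large and $D+T\le g\log g$. Repeat the proof of Theorem \ref{main}(1) with Theorem \ref{wpsets} in place of Theorem \ref{pachsets}. By \eqref{Sw} and \eqref{Xw}, with probability at least $1-C/g$,
$$\dwp(S,X)\le C\sqrt T+C\left(\frac{D+T}{g\log g}\right)^{1/8}\sqrt g\log g.$$
The second term absorbs the first. It also absorbs the contribution of the exceptional event, which is at most $(C/g)\diam\M_g$.

For Theorem \ref{conc}, both sets lie in $\M_g^*$. By \eqref{Xw}, their images in $\U_g$ satisfy \eqref{large} with $D=C\delta g\log g$. Apply Theorem \ref{wpsets} and \eqref{Xw}. \qed

\subsection{Proof of Corollary \ref{iff}}

If $|\mathcal F_g|\ge g^{(2-o(1))g}$, then Theorem \ref{wp} applies with $D=o(g\log g)$. Since $\diam\M_g$ has order $\sqrt g\log g$, the measures equidistribute. The count in the proof of Theorem \ref{simple} shows that this covers the set of all surfaces with $T_g$ triangles.

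Conversely, suppose that $|\mathcal F_g|\le g^{(2-\delta)g}$ for some $\delta>0$ and infinitely many $g$. Let $\M_g^{\ge1}$ be the set of surfaces with systole at least $1$. We use two facts from \cite[Section 1]{Wu26}. First, $\mu_g(\M_g^{\ge1})\ge1/3$ for large $g$. Second, a Weil--Petersson $r$-ball centered in $\M_g^{\ge1}$ meets $\M_g^{\ge1}$ in volume at most $\exp(Cg+Cr\sqrt g)$. By doubling the radius, the same bound holds for any center.

Take $r=c\,\delta\sqrt g\log g$ with $c$ small. Then the $r$-neighborhood of $\mathcal F_g$ meets $\M_g^{\ge1}$ in $\mu_g$-measure at most $C^gg^{-\delta g/2}$. So in any coupling, the two surfaces are at distance at least $r$ with probability at least $1/4$, for infinitely many $g$. The measures do not equidistribute. \qed

\begin{thebibliography}{Wolp75}

\bibitem[BM04]{BM04} R. Brooks and E. Makover, Random construction of Riemann surfaces, J. Differential Geom. 68 (2004), 121--157.

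\bibitem[CP12]{CP12} W. Cavendish and H. Parlier, Growth of the Weil--Petersson diameter of moduli space, Duke Math. J. 161 (2012), 139--171.

\bibitem[DP19]{DP19} V. Disarlo and H. Parlier, The geometry of flip graphs and mapping class groups, Trans. Amer. Math. Soc. 372 (2019), 3809--3844.

\bibitem[GPY11]{GPY11} L. Guth, H. Parlier and R. Young, Pants decompositions of random surfaces, Geom. Funct. Anal. 21 (2011), 1069--1090.

\bibitem[HZ86]{HZ86} J. Harer and D. Zagier, The Euler characteristic of the moduli space of curves, Invent. Math. 85 (1986), 457--485.

\bibitem[Hat91]{Hat91} A. Hatcher, On triangulations of surfaces, Topology Appl. 40 (1991), 189--194.

\bibitem[JL23]{JL23} S. Janson and B. Louf, Unicellular maps vs.\ hyperbolic surfaces in large genus: simple closed curves, Ann. Probab. 51 (2023).

\bibitem[Mar86]{Mar86} K. Marton, A simple proof of the blowing-up lemma, IEEE Trans. Inform. Theory 32 (1986), 445--446.

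\bibitem[Mas76]{Mas76} H. Masur, Extension of the Weil--Petersson metric to the boundary of Teichm\"uller space, Duke Math. J. 43 (1976), 623--635.

\bibitem[Mau79]{Mau79} B. Maurey, Construction de suites sym\'etriques, C. R. Acad. Sci. Paris S\'er. A--B 288 (1979), A679--A681.

\bibitem[Mir10]{Mir10} M. Mirzakhani, On Weil--Petersson volumes and geometry of random hyperbolic surfaces, Proceedings of the ICM, Volume II (2010), 1126--1145.

\bibitem[Mir13]{Mir13} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus, J. Differential Geom. 94 (2013), 267--300.

\bibitem[MZ15]{MZ15} M. Mirzakhani and P. Zograf, Towards large genus asymptotics of intersection numbers on moduli spaces of curves, Geom. Funct. Anal. 25 (2015), 1258--1289.

\bibitem[MP02]{MP02} T. W. M\"uller and J.-C. Puchta, Character theory of symmetric groups and subgroup growth of surface groups, J. London Math. Soc. 66 (2002), 623--640.

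\bibitem[STT92]{STT92} D. Sleator, R. Tarjan and W. Thurston, Short encodings of evolving structures, SIAM J. Discrete Math. 5 (1992), 428--450.

\bibitem[Tan97]{Tan97} H. Tanigawa, Grafting, harmonic maps and projective structures on surfaces, J. Differential Geom. 47 (1997), 399--419.

\bibitem[Vas24]{Vas24} S. Vasudevan, Large genus bounds for the distribution of triangulated surfaces in moduli space, Geom. Funct. Anal. 34 (2024); arXiv:2108.07241.

\bibitem[Wolf89]{Wolf89} M. Wolf, The Teichm\"uller theory of harmonic maps, J. Differential Geom. 29 (1989), 449--479.

\bibitem[Wolp75]{Wolp75} S. Wolpert, Noncompleteness of the Weil--Petersson metric for Teichm\"uller space, Pacific J. Math. 61 (1975), 573--577.

\bibitem[Wu26]{Wu26} Y. Wu, The Weil--Petersson diameter of moduli space for large genus, arXiv:2610.19707 (2026).

\end{thebibliography}

\end{document}
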